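\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Rigidity of Liouville entropy and Lyapunov exponents for three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homeomorphism which conjugates two Reeb flows on closed $3$-manifolds preserves the Liouville measure on the set where the Lyapunov exponent is positive. It also preserves the exponents of every ergodic measure not carried by a closed orbit. In particular, the entropy of the unnormalized Liouville measure is an invariant of topological conjugacy. Neither flow is assumed to be hyperbolic or generic. The same holds for orbit equivalences of exact volume preserving flows which preserve the actions of closed orbits. We deduce that a Reeb flow topologically conjugate to an Anosov Reeb flow is Anosov, and that the conjugacy is smooth.
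\end{abstract}

\maketitle

\section{Introduction}

This paper studies which invariants of smooth ergodic theory are determined by the topological conjugacy class of a Reeb flow in dimension three. Here a \emph{topological conjugacy} between flows $\phi_t$ on $Y$ and $\phi'_t$ on $Y'$ is a homeomorphism $h\colon Y\to Y'$ with $h\circ\phi_t=\phi'_t\circ h$ for all $t$. The Reeb flow of a contact form $\alpha$ preserves the \emph{Liouville measure} $m=\alpha\wedge d\alpha$. Its \emph{Lyapunov exponent}, \emph{Pesin set} and \emph{Liouville entropy} are
\begin{equation}\label{eq:def}
\lambda(x)=\limsup_{t\to\infty}\frac1t\log\|D\phi_t(x)\|,\qquad
P=\{\lambda>0\},\qquad \Ent(\phi)=\int_Y\lambda\,dm .
\end{equation}
Throughout the paper \emph{the measure $m$ is not normalized}. By Pesin's formula \cite{Pe}, $\Ent(\phi)$ is $m(Y)$ times the Kolmogorov--Sinai entropy of $m/m(Y)$. The main examples are the geodesic flows of closed Riemannian or Finsler surfaces.

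All three objects in \eqref{eq:def} are defined by derivatives, and for general volume preserving flows a conjugacy does not respect them. For instance, suspend an area preserving perturbation of a hyperbolic automorphism of $\mathbb{T}^2$ under a constant roof. The result is conjugate to the unperturbed suspension, and it usually has smaller entropy.

For Reeb flows, rigidity is known in the presence of hyperbolicity. In 1987 Feldman and Ornstein \cite{FO} proved that a conjugacy between geodesic flows of negatively curved surfaces is $C^1$, by an argument which applies to contact Anosov flows in dimension three. Otal \cite{Ot} and Croke \cite{Cr} proved marked length spectrum rigidity for such surfaces, and Croke, Fathi and Feldman \cite{CFF} allowed one metric to be nonpositively curved and the other to have no conjugate points. Hamenst\"adt \cite{Ham} showed that a conjugacy between negatively curved geodesic flows preserves the Liouville measure when one of the Anosov splittings is $C^1$. More recently, Gogolev and Rodriguez Hertz \cite{GRH} treated pairs of volume preserving Anosov flows in dimension three, and Florio and Leguil \cite{FL} treated pairs of basic sets of contact Axiom A flows.

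These results do not apply to flows in which chaotic and regular motion coexist. Nor do they apply to the geodesic flows of positive Liouville entropy on the sphere constructed by Donnay \cite{Do}, Burns and Gerber \cite{BG}, and Clarke \cite{Cl}. To our knowledge it has remained open whether a Reeb flow with positive Liouville entropy can be conjugate to one with zero Liouville entropy.

We show that it cannot. The precise statement is Theorem \ref{thm:main}. For a topological conjugacy $h$ between any two Reeb flows on closed $3$-manifolds it gives
\[
h_*(m|_P)=m'|_{P'},\qquad \Ent(\phi)=\Ent(\phi'),\qquad \int\lambda'\,d(h_*\nu)=\int\lambda\,d\nu ,
\]
where $\nu$ is any invariant measure which gives zero mass to each closed orbit. If $\phi$ is Anosov, then so is $\phi'$, and $h$ is $C^\infty$ (Corollary \ref{cor:anosov}). This removes the hypothesis on the second flow from the Feldman--Ornstein theorem.

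\begin{remark}
The first identity does not extend to the complement of $P$. The Hopf flow on $S^3$ commutes with a lift of every orientation preserving homeomorphism of $S^2$.
\end{remark}

The proof rests on the fact that the period of a closed Reeb orbit is its linking number with the Liouville measure. This goes back to Arnold \cite{Ar}; see also \cite{BHS}. Such linking numbers are topological, for the same reason as Schwartzman's asymptotic cycles \cite{Schw} and the invariants of Gambaudo and Ghys \cite{GG}. Hence $m$ and $h^{-1}_*m'$ link the closed orbits of $\phi$ in the same way. We then show that these linking numbers determine the flux of a measure through any rectangle bounded by the stable and unstable manifolds of a closed orbit. For the Liouville measure this is the relation between periods and symplectic area found in \cite{Ot,Ham,FL}. What is new here is that the relation is proved for singular measures too, so that no hyperbolicity of $\phi'$ is needed.

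We mention two related results. Croke and Kleiner \cite{CK} proved that $C^1$ conjugacies of geodesic flows preserve the total volume. Edtmair and Seyfaddini \cite{ES} proved the invariance of helicity under topological conjugacies which are assumed to preserve volume and orientation.

\section{Preliminaries}

In this section we fix the class of flows under consideration and state the results from hyperbolic dynamics that we use. Manifolds are closed and connected, forms and vector fields are $C^\infty$, and measures are finite and nonnegative.

\subsection{Basic review of exact flows}

\begin{definition}
An \emph{exact flow} $(Y,\alpha,\phi)$ consists of a $3$-manifold $Y$, a $1$-form $\alpha$, and the flow $\phi$ of a nowhere vanishing vector field $X$ such that $\iota_X\Omega=d\alpha$ for a volume form $\Omega$. We orient $Y$ by $\Omega$ and denote the associated invariant measure by $m$. The \emph{action} of a closed orbit $\gamma$ is $A(\gamma)=\int_\gamma\alpha$.
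\end{definition}

A Reeb flow is exact, with $\Omega=\alpha\wedge d\alpha$, and its actions are its periods. The Hamiltonian flow on a compact connected regular energy level of an exact symplectic $4$-manifold is also exact. We define $\lambda$, $P$ and $\Ent$ for exact flows by \eqref{eq:def}.

The exponents of an ergodic measure are $\lambda$, $0$ and $-\lambda$. For an invariant measure $\rho$, the subadditive ergodic theorem gives
\begin{equation}\label{eq:L}
L(\rho):=\int\lambda\,d\rho=\inf_{n\geq1}\frac1n\int\log\|D\phi_n\|\,d\rho .
\end{equation}
Thus $L$ is upper semicontinuous in the weak-$*$ topology, and $\Ent(\phi)=L(m)$. If $\delta_\gamma$ is the measure $dt$ on a closed orbit $\gamma$, then $L(\delta_\gamma)$ is the logarithm of the spectral radius of the linearized return map.

A \emph{transversal} is a smoothly embedded closed disc $D$ transverse to $X$, oriented by $d\alpha$. In a flow box over $D$, an invariant measure has the form $\rho=\rho_D\otimes dt$. We call $\rho_D$ the \emph{flux} of $\rho$. Fluxes are preserved by holonomy along the flow, they determine $\rho$, and $m_D=d\alpha|_D$.

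\begin{definition}
An invariant measure is \emph{diffuse} if it gives zero mass to each closed orbit. Equivalently, its fluxes have no atoms.
\end{definition}

For a diffuse measure, the flux of a ball of radius $r$ in a fixed transversal tends to zero with $r$, uniformly in the center.

\subsection{Hyperbolic orbits and measures}

We write $W^s$ and $W^u$ for the weak stable and unstable manifolds, which are flow invariant surfaces. We use the standard theory of compact hyperbolic sets as in \cite{FH}. By a theorem of Hartman \cite{Har}, a smooth surface diffeomorphism is $C^1$ conjugate to its linear part near a saddle.

From the nonuniform theory we need the next two theorems; see \cite{BP} for a general account.

\begin{theorem}[Pesin \cite{Pe}]\label{thm:pesin}
Up to a null set, $P$ is a countable union of invariant sets of positive measure, on each of which $m$ is ergodic. Almost every $x\in P$ has local weak stable and unstable manifolds. They are $C^1$, transverse at $x$, and depend measurably on $x$.
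\end{theorem}

\begin{theorem}[Katok]\label{thm:katok}
Let $\nu$ be a diffuse ergodic probability measure with $L(\nu)>0$.
\begin{enumerate}
\item There are hyperbolic closed orbits, each having a transverse homoclinic orbit, whose invariant probability measures $\nu_n$ satisfy $\nu_n\to\nu$ and $L(\nu_n)\to L(\nu)$.
\item There is a hyperbolic closed orbit $\gamma$ such that, for $\nu$-almost every $x$, the local weak stable manifold of $x$ is a $C^1$ limit of discs in $W^s(\gamma)$, and the local weak unstable manifold of $x$ is a $C^1$ limit of discs in $W^u(\gamma)$.
\end{enumerate}
\end{theorem}

These are the usual consequences of Katok's closing lemma and the inclination lemma. See \cite{Ka,KM,WS} for diffeomorphisms and \cite{LY,LS,BCL} for flows without fixed points.

\begin{lemma}\label{lem:null}
Let $\rho$ be diffuse and let $x$ belong to a compact hyperbolic set. Then $\rho(W^s(x))=\rho(W^u(x))=0$.
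\end{lemma}

\begin{proof}
Fix finitely many transversals whose interiors meet every orbit segment of length one. The surface $W^s(x)$ is swept out by the orbits through countably many short arcs lying in transversals. Forward holonomy maps each such arc injectively onto arbitrarily short arcs in the fixed transversals. It preserves the flux, so the flux of the arc is zero. Reversing time gives the claim for $W^u(x)$.
\end{proof}

\section{Rigidity theorem}

In this section we state the main theorem. We first explain how an orbit equivalence acts on invariant measures, and construct the linking numbers that it preserves. Objects attached to a second exact flow $(Y',\alpha',\phi')$ carry a prime.

\subsection{Orbit equivalences and invariant measures}\label{ssec:transport}

\begin{definition}
An \emph{orbit equivalence} is a homeomorphism $h\colon Y\to Y'$ which maps oriented orbits onto oriented orbits. It \emph{preserves actions} if $A'(h\gamma)=A(\gamma)$ for every closed orbit $\gamma$.
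\end{definition}

A topological conjugacy between Reeb flows preserves actions.

Since the flows have no fixed points, there is a continuous cocycle $\tau$ with $h(\phi_tx)=\phi'_{\tau(x,t)}(hx)$. For an invariant measure $\rho$, define $h_\#\rho$ by
\begin{equation}\label{eq:sharp}
\int G\,d(h_\#\rho)=\int_Y\int_0^{\tau(x,1)}G(\phi'_s(hx))\,ds\,d\rho(x).
\end{equation}
This measure is invariant, because the right-hand side vanishes when $G$ is the derivative of a smooth function along $X'$. If $h$ is a conjugacy, then $h_\#=h_*$.

Let $D$ and $D'$ be transversals centered at $x$ and $hx$. Applying $h$ and then sliding along the flow defines a homeomorphism $k$ between neighborhoods of these points in $D$ and $D'$. Evaluating \eqref{eq:sharp} in a flow box gives, on these neighborhoods,
\begin{equation}\label{eq:flux}
(h_\#\rho)_{D'}=k_*\rho_D .
\end{equation}
It follows from \eqref{eq:sharp} and \eqref{eq:flux} that $h_\#$ is linear, order preserving and weak-$*$ continuous, with inverse $(h^{-1})_\#$. It preserves ergodicity and diffuseness, and $h_\#\delta_\gamma=\delta_{h\gamma}$.

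\subsection{Construction of the linking numbers}

Let $\Gamma$ be a finite union of distinct closed orbits $\gamma_i$, let $c\in H^1(Y\setminus\Gamma;\R)$, and let $\rho$ be diffuse. Suppose that $B\subset Y\setminus\Gamma$ is a small closed ball centered at $x$, and that $\phi_tx\in B$. Closing the orbit segment inside $B$ gives a loop $\ell(x,t)$, well defined up to homotopy in $Y\setminus\Gamma$.

Let $b(x,t)$ be a measurable additive cocycle, defined on an invariant set of full $\rho$-measure and bounded for $0\le t\le1$. We say that $b$ \emph{represents} $c$ if almost every $x$ has such a ball for which
\[
\sup\bigl\{|b(x,t)-c(\ell(x,t))| : t>0,\ \phi_tx\in B\bigr\}<\infty .
\]

\begin{lemma}
The class $c$ has a representative $b$, and the number
\[
\langle\rho,c\rangle:=\int b(x,1)\,d\rho(x)
\]
does not depend on its choice.
\end{lemma}

\begin{proof}
By Birkhoff's theorem, $b(x,t)/t$ converges almost everywhere to a function with integral $\int b(x,1)\,d\rho$. By Poincar\'e recurrence, two representatives have the same limit almost everywhere.

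For existence, take positively oriented tubular coordinates $(t,r,\vartheta)$ around each $\gamma_i$, with $t$ increasing along the orbit and $(r,\vartheta)$ polar. The class $c$ contains a closed form $\theta$ which equals $a_i\,d\vartheta/2\pi+b_i\,dt$ near $\gamma_i$, for constants $a_i$ and $b_i$. The function $\theta(X)$ is bounded, since the components of $X$ normal to $\gamma_i$ are $O(r)$. Its integral along orbit segments represents $c$.
\end{proof}

Here $a_i=c(\mu_i)$, where $\mu_i$ is the positively oriented meridian of $\gamma_i$.

\begin{lemma}\label{lem:linking}
Let $h$ be an orbit equivalence which preserves actions, and let $\widetilde m=(h^{-1})_\#m'$. Then for all $\Gamma$ and $c$,
\[
\langle\widetilde m,c\rangle=\deg(h)\,\langle m,c\rangle .
\]
\end{lemma}

\begin{proof}
We have $\theta(X)\,\Omega=\theta\wedge d\alpha=d(\alpha\wedge\theta)$. Apply Stokes' theorem outside the tubes of radius $r$ around $\Gamma$, and let $r\to0$. This gives
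\begin{equation}\label{eq:stokes}
\langle m,c\rangle=\sum_i c(\mu_i)A(\gamma_i).
\end{equation}

Let $c'=(h^{-1})^*c\in H^1(Y'\setminus h\Gamma;\R)$, and choose a form $\theta'$ for $c'$ as above. The cocycle
\[
b(x,t)=\int_0^{\tau(x,t)}\theta'(X')(\phi'_s(hx))\,ds
\]
represents $c$, because $h$ maps a small ball around $x$ into a ball in $Y'\setminus h\Gamma$. So \eqref{eq:sharp} gives $\langle\widetilde m,c\rangle=\langle m',c'\rangle$.

By naturality of the duality $H_2(Y,Y\setminus\Gamma)\cong H^1(\Gamma)$, the loop $h\mu_i$ is homologous to $\deg(h)\mu'_i$ in $Y'\setminus h\Gamma$. Hence $c'(\mu_i')=\deg(h)\,c(\mu_i)$. Now apply \eqref{eq:stokes} to both flows.
\end{proof}

\subsection{Main theorem and corollaries}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $h$ be an orbit equivalence between two exact flows which preserves actions. Then:
\begin{enumerate}
\item $h_\#(m|_P)=m'|_{P'}$;
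\item $L'(h_\#\rho)=L(\rho)$ for every diffuse invariant measure $\rho$;
\item if $\gamma$ is a hyperbolic closed orbit with a transverse homoclinic orbit, then $h\gamma$ is hyperbolic, and the multipliers of $\gamma$ and $h\gamma$ have the same absolute values.
\end{enumerate}
In particular, $\Ent(\phi)=\Ent(\phi')$.
\end{theorem}

The first corollary is a special case.

\begin{corollary}
Topologically conjugate Reeb flows on closed $3$-manifolds have the same Liouville entropy. The conjugacy is an isomorphism between the measure preserving flows $(P,m,\phi)$ and $(P',m',\phi')$. This applies to the geodesic flows of arbitrary closed Riemannian or Finsler surfaces.
\end{corollary}

The second is proved in Section \ref{sec:anosov}.

\begin{corollary}\label{cor:anosov}
Let $h$ be a topological conjugacy between Reeb flows on closed $3$-manifolds. If one flow is Anosov, then so is the other, and $h$ is a $C^\infty$ diffeomorphism.
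\end{corollary}

\begin{remark}
Theorem \ref{thm:main} makes no claim about the multipliers of a closed orbit when neither it nor its image has a transverse homoclinic orbit. The proof is limited to dimension three, where closed orbits link with invariant measures.
\end{remark}

For the rest of the paper, $h$ is as in Theorem \ref{thm:main} and $\widetilde m=(h^{-1})_\#m'$. The measure $\widetilde m$ is diffuse and $\phi$-invariant, but a priori it may be singular with respect to $m$.

\section{Proof of the invariance of areas}

In this section we prove Lemma \ref{lem:rectangle}, which says that $m$ and $\widetilde m$ have the same flux through the following sets.

\begin{definition}
A \emph{homoclinic rectangle} is a closed topological disc $R$ in a transversal $D$, bounded by four smooth arcs which meet transversally at the corners and lie alternately in $W^s(\gamma)$ and $W^u(\gamma)$, for one hyperbolic closed orbit $\gamma$. A corner is allowed to lie on $\gamma$.
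\end{definition}

Fix a compact hyperbolic set $K$. Call an arc \emph{admissible} if it lies in a transversal and in the weak stable or unstable manifold of a point of $K$. A \emph{strip} is a singular $2$-chain obtained by flowing an admissible arc for a time which depends continuously on the point. For $1$-chains, we write $\equiv$ for equality modulo boundaries of strips, up to subdivision and reparametrization.

\begin{lemma}\label{lem:chain}
Let $Z$ be an integer combination of closed orbits, and let $\Gamma$ be the union of these orbits. Suppose that $Z\equiv\sum_j\sigma_j$, where each $\sigma_j$ is a closed curve made of admissible arcs in a transversal $D_j$, with bounded winding number function $w_j$. Then there is a class $c\in H^1(Y\setminus\Gamma;\R)$ such that, for every diffuse $\rho$,
\[
\langle\rho,c\rangle=\sum_j\int w_j\,d\rho_{D_j}.
\]
\end{lemma}

\begin{proof}
The curve $\sigma_j$ bounds a $2$-chain in $D_j$ with multiplicity $w_j$. Adding strips to these chains, we get a $2$-chain $S$ with $\partial S=Z$. Let $c$ be the intersection number with $S$, with the sign for which orbits cross transversals positively.

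By Lemma \ref{lem:null}, almost every orbit misses the strips and the curves $\sigma_j$. On these orbits set
\[
b(x,t)=\sum_j\ \sum_{0\le s<t,\ \phi_sx\in D_j}w_j(\phi_sx).
\]
This cocycle is bounded for $t\le1$, since return times to a transversal are bounded below. Almost every $x$ has a ball $B$ disjoint from $\Gamma$, from the strips and from all the $D_j$. For this ball, $b(x,t)=c(\ell(x,t))$ whenever $\phi_tx\in B$. Thus $b$ represents $c$, and $\int b(x,1)\,d\rho$ is the stated sum.
\end{proof}

\begin{lemma}\label{lem:rectangle}
Every homoclinic rectangle $R\subset D$ satisfies $\widetilde m_D(R)=m_D(R)$.
\end{lemma}

\begin{proof}
Label the corners $x_1,\dots,x_4$ in positive order, so that the sides $[x_1,x_2]$ and $[x_3,x_4]$ lie in $W^s(\gamma)$. The union of $\gamma$ with the orbits of the corners is a compact hyperbolic set. Let $K$ be the maximal invariant set in a small compact neighborhood of it, so that $K$ is hyperbolic too.

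Fix a small transversal $\Sigma$ centered at a point $p\in\gamma$, with coordinates whose axes are the local stable and unstable curves of $p$. Let $\varepsilon>0$ be small. The constants below do not depend on $\varepsilon$.

\medskip
\emph{Reduction to four loops.}
Flow the two stable sides forward to arcs in the stable axis of $\Sigma$ within distance $\varepsilon$ of $p$. Flow the two unstable sides backward to such arcs in the unstable axis. The corner $x_i$ then lies on an orbit segment $o_i$, which runs from a point $u_i$ of the unstable axis to a point $s_i$ of the stable axis. Write $o_i=o_i^-+o_i^+$ for the parts before and after $x_i$. The strips swept out by the first two sides give
\begin{align*}
[x_1,x_2]&\equiv(o_1^++[s_1,p])-(o_2^++[s_2,p]),\\
[x_2,x_3]&\equiv([p,u_3]+o_3^-)-([p,u_2]+o_2^-),
\end{align*}
and the other two sides are similar. With $\ell_i=[p,u_i]+o_i+[s_i,p]$, the sum is
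\begin{equation}\label{eq:four}
\partial R\equiv\ell_1-\ell_2+\ell_3-\ell_4 .
\end{equation}

\medskip
\emph{Closing the loops.}
By the closing lemma for hyperbolic sets, $o_i$ is $O(\varepsilon)$-shadowed by a closed orbit $\gamma_i\subset K$. This orbit may be multiply covered, and it starts and ends at a point $y_i\in\Sigma$. Let $v_i$ be the intersection of the unstable axis with the local stable curve of $y_i$.

Transport the unstable arc $[u_i,v_i]$ and the stable arc $[v_i,y_i]$ by holonomy along $o_i$. The stable arc keeps length $O(\varepsilon)$. By the shadowing, the endpoints of the unstable arc therefore stay $O(\varepsilon)$ apart. As long as an unstable arc is shorter than a fixed constant, its length is comparable to the distance between its endpoints. By continuity, the unstable arc also keeps length $O(\varepsilon)$.

The two arcs return to $\Sigma$ as an unstable arc $[s_i,v_i']$ and a stable arc $[v_i',y_i]$. The strips that they sweep out show that
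\begin{equation}\label{eq:six}
\ell_i-\gamma_i\equiv\sigma_i:=[p,u_i]+[u_i,v_i]+[v_i,y_i]+[y_i,v_i']+[v_i',s_i]+[s_i,p].
\end{equation}
The closed curve $\sigma_i$ lies in a ball $B(p,C\varepsilon)\subset\Sigma$. Each of its six arcs is a graph over one of the axes, because local stable and unstable curves vary continuously in the $C^1$ topology on $K$. Given a point off such a graph, some ray from that point misses the graph. Hence the winding numbers of $\sigma_i$ are at most $6$ in absolute value. They vanish outside the ball.

\medskip
\emph{Comparison of the fluxes.}
By \eqref{eq:four} and \eqref{eq:six},
\[
\gamma_1-\gamma_2+\gamma_3-\gamma_4\equiv\partial R-\sigma_1+\sigma_2-\sigma_3+\sigma_4 .
\]
Lemma \ref{lem:chain} gives a class $c_\varepsilon$ such that
\[
|\langle\rho,c_\varepsilon\rangle-\rho_D(R)|\le24\,\rho_\Sigma(B(p,C\varepsilon))
\]
for every diffuse $\rho$. The right-hand side tends to zero with $\varepsilon$. Taking $\rho=m$ and $\rho=\widetilde m$, we deduce from Lemma \ref{lem:linking} that $\widetilde m_D(R)=\deg(h)\,m_D(R)$. Since $m_D(R)>0$ and $\widetilde m_D(R)\geq0$, the degree is $1$.
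\end{proof}

\section{Proof of the invariance of exponents}

In this section we prove parts (3) and (2) of Theorem \ref{thm:main}, in that order.

\begin{lemma}\label{lem:multiplier}
If $\gamma$ is a hyperbolic closed orbit with a transverse homoclinic orbit, then $L'(\delta_{h\gamma})=L(\delta_\gamma)$.
\end{lemma}

\begin{proof}
Take transversals $\Sigma$ and $\Sigma'$ centered at $p\in\gamma$ and $p'=hp$. Let $F$ and $F'$ be the squares of the local return maps. The local homeomorphism $k$ of Section \ref{ssec:transport} conjugates $F$ to $F'$. Choose $C^1$ coordinates at $p$ in which
\[
F(u,v)=(\Lambda u,\Lambda^{-1}v),\qquad\Lambda>1 .
\]
Let $\Lambda'\ge1$ be the spectral radius of $DF'(p')$. Since $F'$ preserves area, this is also the spectral radius of $DF'(p')^{-1}$. We must show that $\Lambda'=\Lambda$.

Fix $\delta>0$. Choose a norm and a convex coordinate neighborhood $V'$ of $p'$ on which both $F'$ and its inverse are $(\Lambda'+\delta)$-Lipschitz. Choose $a>0$ with $k([-2a,2a]^2)\subset V'$.

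\medskip
\emph{A sequence of rectangles.}
After changing the signs of the coordinates if necessary, an arc of $W^u(\gamma)$ crosses the positive $v$-axis transversally, and an arc of $W^s(\gamma)$ crosses the positive $u$-axis transversally. Iterate the first arc forward and the second backward. We obtain functions $f,g\colon[0,a]\to(0,a)$, with derivatives less than $1/2$ in absolute value, such that
\[
\{v=g(u)\}\subset W^u(\gamma),\qquad\{u=f(v)\}\subset W^s(\gamma).
\]
For $n\geq0$, the set
\[
Q_n=\bigl\{(u,v)\in[0,a]^2 : v\le g(u),\ u\le\Lambda^{-n}f(\Lambda^{-n}v)\bigr\}
\]
is a homoclinic rectangle, and $F^j(Q_n)\subset[0,a]^2$ for $0\le j\le n$. By \eqref{eq:flux} and Lemma \ref{lem:rectangle}, $m'_{\Sigma'}(kQ_n)=m_\Sigma(Q_n)$. Hence
\begin{equation}\label{eq:area}
C^{-1}\Lambda^{-n}\le m'_{\Sigma'}(kQ_n)\le C\Lambda^{-n}
\end{equation}
with $C$ independent of $n$.

\medskip
\emph{The inequality $\Lambda'\ge\Lambda$.}
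Choose $b>0$ with $2b\le\min f$ and $2b\le\min g$. Let $z_n=(b\Lambda^{-n},b)\in Q_n$. Suppose that the orbit of a point $(u,v)$ stays within $b/2$ of the orbit of $z_n$, in the maximum norm, for $0\le j\le n$. Then both $v$ and $\Lambda^nu$ lie in $(0,2b)$, so $(u,v)\in Q_n$.

By uniform continuity of $k^{-1}$, there is an $\eta>0$ such that, for all $z\in[0,a]^2$, the $\eta$-ball around $kz$ lies in the image under $k$ of the $b/2$-ball around $z$. Let $n=2N$, and let $B'$ be the ball of radius $\eta(\Lambda'+\delta)^{-N}$ around $k(F^Nz_n)$. For $|j|\le N$, the set $(F')^j(B')$ lies within $\eta$ of $k(F^{N+j}z_n)$. Therefore
\[
(F')^{-N}(B')\subset kQ_n .
\]
The map $F'$ preserves area, and the area of $B'$ is comparable to $(\Lambda'+\delta)^{-n}$. By \eqref{eq:area}, $(\Lambda'+\delta)^{-n}=O(\Lambda^{-n})$ along even $n$. So $\Lambda'+\delta\ge\Lambda$ for every $\delta>0$.

\medskip
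\emph{The inequality $\Lambda'\le\Lambda$.}
We now know that $p'$ is a saddle, so we may take $V'$ inside a $C^1$ linearizing chart. The points which stay in $V'$ for $n$ iterates then form a set of area $O((\Lambda')^{-n})$. This set contains $kQ_n$, so the lower bound in \eqref{eq:area} gives $\Lambda'\le\Lambda$.
\end{proof}

\begin{lemma}\label{lem:exponent}
Every diffuse invariant measure $\rho$ satisfies $L'(h_\#\rho)=L(\rho)$.
\end{lemma}

\begin{proof}
First let $\nu$ be a diffuse ergodic probability measure. If $L(\nu)>0$, take $\nu_n$ as in Theorem \ref{thm:katok}(1). Then $h_\#\nu_n\to h_\#\nu$. Upper semicontinuity and Lemma \ref{lem:multiplier} give
\[
L'(h_\#\nu)\ge\limsup_{n\to\infty}L'(h_\#\nu_n)=\lim_{n\to\infty}L(\nu_n)=L(\nu).
\]
If $L(\nu)=0$, this inequality is trivial. Applying it to $h^{-1}$ and to the normalization of $h_\#\nu$, we get equality.

For general $\rho$, use the ergodic decomposition, with which $h_\#$, $L$ and $L'$ commute. Each flow has only countably many hyperbolic closed orbits. Since $\rho$ is diffuse, almost every component is therefore either diffuse, or carried by a closed orbit $\gamma$ such that neither $\gamma$ nor $h\gamma$ is hyperbolic. In the second case both exponents vanish.
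\end{proof}

\section{Proof of the main theorem}

It remains to pass from rectangles to arbitrary measurable subsets of the Pesin set.

\begin{lemma}\label{lem:density}
We have $\widetilde m\ge m|_P$.
\end{lemma}

\begin{proof}
Let $P_0$ be one of the ergodic components in Theorem \ref{thm:pesin}. Let $\gamma$ be the closed orbit given for it by Theorem \ref{thm:katok}(2), and let $D$ be a transversal. Through $m_D$-almost every point of $P_0\cap D$ pass a local stable curve and a local unstable curve in $D$. By Lusin's theorem, $P_0\cap D$ is covered, up to a null set, by countably many compact sets $E$ on which these curves have uniform size and vary continuously in the $C^1$ topology.

Let $x$ be a Lebesgue density point of such a set $E$. Choose coordinates centered at $x$, with horizontal and vertical axes tangent to the unstable and stable curves of $x$. As $r\to0$, the set $E$ contains points within $o(r)$ of each of $(\pm r,0)$ and $(0,\pm r)$. Take the stable curves through the first two points and the unstable curves through the other two. After rescaling by $1/r$, they converge in $C^1$ on bounded sets to the four lines which bound $[-1,1]^2$.

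Approximate these four curves by arcs of $W^s(\gamma)$ and $W^u(\gamma)$. For every small $r$ we obtain a homoclinic rectangle $R_r$ with
\[
[-r/2,r/2]^2\subset R_r\subset[-2r,2r]^2 .
\]
The Lebesgue differentiation theorem applies to such sets \cite[Theorem 7.14]{Ru}. Thus, for almost every $x\in E$, the ratio $\widetilde m_D(R_r)/m_D(R_r)$ converges to the density at $x$ of the absolutely continuous part of $\widetilde m_D$ with respect to $m_D$. By Lemma \ref{lem:rectangle}, the ratio is always $1$. Hence $\widetilde m_D\ge m_D|_{P\cap D}$ for every transversal $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (2) and (3) are Lemmas \ref{lem:exponent} and \ref{lem:multiplier}.

By Lemma \ref{lem:density}, $h_\#(m|_P)\le m'$. By part (2), each ergodic component of $m|_P$ is sent to an ergodic measure with positive exponent, which is concentrated on $P'$. Therefore
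\[
h_\#(m|_P)\le m'|_{P'}.
\]
The same argument for $h^{-1}$ gives the reverse inequality, which proves (1). Finally,
\[
\Ent(\phi)=L(m|_P)=L'(m'|_{P'})=\Ent(\phi').\qedhere
\]
\end{proof}

\section{Proof of the Anosov corollary}\label{sec:anosov}

In this section $h$ is a conjugacy between Reeb flows and $\phi$ is Anosov. A H\"older conjugacy does not in general transfer the Anosov property, as Gogolev \cite{Go} showed. For diffeomorphisms it does so when the H\"older exponents are close enough to $1$, by a result of Travis Fisher presented in the same paper. We obtain such exponents from Theorem \ref{thm:main} and then follow that idea.

The flow $\phi$ preserves volume, so it is transitive, and the weak stable and unstable manifolds of each closed orbit are dense. This has two consequences. First, every closed orbit has a transverse homoclinic orbit, so $h$ preserves the exponents of all ergodic measures. Second, every interior point of a transversal is interior to a homoclinic rectangle. Since $P=Y$, the measure $\widetilde m-m$ is nonnegative, and its flux vanishes on these rectangles. Hence $h_*m=m'$, and the maps $k$ of Section \ref{ssec:transport} preserve area.

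Fix an adapted metric on $Y$ and a constant $\kappa>0$ such that
\[
a_t(x):=\log\|D\phi_t|_{E^u(x)}\|\ge\kappa t\qquad(t\ge0),
\]
and likewise for $\phi_{-t}$ on $E^s$.

\begin{lemma}\label{lem:holder}
The maps $k$ and $k^{-1}$ are locally $\beta$-H\"older for every $\beta<1$.
\end{lemma}

\begin{proof}
\emph{The map $k^{-1}$.}
The cocycle $\log\|D\phi'_t(hx)\|-a_t(x)$ is continuous and subadditive, and it has growth rate zero for every ergodic measure. The growth rate of the maximum of such a cocycle is the supremum of its rates over ergodic measures \cite{Schr}. So for each $\delta>0$ there is a $T>0$ with
\[
\log\|D\phi'_T(hx)\|\le a_T(x)+\delta T\qquad\text{for all }x\in Y .
\]
Let $r=d(hx,hy)$ be small. By iteration and uniform continuity,
\[
d(\phi'_thx,\phi'_thy)\le Cr\,e^{a_t(x)+2\delta t}
\]
as long as the right-hand side is below a fixed small constant. Put $\beta=\kappa/(\kappa+2\delta)$. By uniform continuity of $h^{-1}$, the orbits of $x$ and $y$ stay close up to a time $t$ with $e^{-a_t(x)}=O(r^\beta)$. By bounded distortion, the unstable component of their separation at time zero is $O(r^\beta)$. Reversing time gives the same bound for the stable component. Thus $k^{-1}$ is locally $\beta$-H\"older, and $\delta$ was arbitrary.

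\medskip
\emph{The map $k$.}
Let $z$ and $w$ be points of the transversal at small distance $r$. The image of the segment $[z,w]$ is connected and has diameter at least $d(kz,kw)$. By the first part, its neighborhood of radius $s=c\,r^{1/\beta}$ lies in $k(B(z,2r))$, for a suitable constant $c>0$. This neighborhood has area at least a constant times $s\,d(kz,kw)$. Since $k$ preserves area,
\[
d(kz,kw)\le Cr^{2-1/\beta}.
\]
The exponent tends to $1$ as $\beta\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
Fix finitely many maps $k$, with compact subdiscs of their domains whose interiors meet every orbit segment of length one. We measure the separation of two nearby orbits on these transversals.

Suppose that a nonzero vector $w\in\ker\alpha'_{x'}$ satisfies $\sup_{s\in\R}\|D\phi'_sw\|<\infty$. Choose $M>0$ such that the second derivatives of $\phi'_s$ are $O(e^{M|s|})$. For large $t$, let
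\[
r=e^{-Mt},\qquad y'=\exp_{x'}(rw).
\]
By Taylor's formula, $d(\phi'_sx',\phi'_sy')=O(r)$ for $|s|\le t+1$. Since $w$ is transverse to $X'$, the separation of these two orbits near time zero is at least $cr$.

The orbits of $h^{-1}x'$ and $h^{-1}y'$ stay close for $|s|\le t+1$. By Lemma \ref{lem:holder}, their separation is at least $c'r^{1/\beta}$ near time zero, and it is $O(r^\beta)$ near the times $\pm t$. Hyperbolicity of $\phi$ then gives
\[
r^{1/\beta}\le Ce^{-\kappa t}r^\beta ,
\]
with $C$ independent of $t$. This fails for large $t$ if $\beta$ is chosen so that $M(1/\beta-\beta)<\kappa$.

Hence the linearized flow on $\ker\alpha'$ has no nonzero bounded orbit. A linear flow with this property over a compact chain recurrent base is hyperbolic \cite{Se}. Since $\phi'$ preserves volume, it is chain recurrent, and so it is Anosov.

By a theorem of de la Llave and Moriy\'on \cite{LM}, a topological conjugacy between transitive $C^\infty$ Anosov flows in dimension three is $C^\infty$ if corresponding closed orbits have the same Lyapunov exponents. By Theorem \ref{thm:main}(3), this applies to $h$ and to $h^{-1}$.
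\end{proof}

\end{document}
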